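\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{coroll}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[prop]{Remark}

\begin{document}

\title[Exact generation from ambiguous grammars]{Exact uniform
generation from ambiguous context-free grammars in polylogarithmic
parallel time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a context-free grammar in Chomsky normal form and a length $n$,
we generate a word of that length with exactly the uniform
distribution, by a probabilistic Boolean circuit of polynomial size and
polylogarithmic depth. The circuit reports failure with a prescribed
small probability, but all words are equally likely. Such generators
were known for grammars of polynomially bounded ambiguity; we make no
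assumption on ambiguity. To our knowledge, the result is new even for
sequential algorithms with a polynomial worst-case running time, and
even for nondeterministic finite automata. We also show that the
approximate counting problems \#CFG and \#NFA are in RNC. The generator
runs a randomly thinned population of derivations. A final acceptance
test cancels exactly the bias caused by limiting the size of this
population.
\end{abstract}

\subjclass[2020]{68W20, 68Q45, 68W10, 65C05}
\keywords{Uniform generation, context-free grammars, ambiguity,
approximate counting, RNC, sequential Monte Carlo.}

\maketitle

A uniformly distributed parse tree with $n$ leaves can be drawn by
dynamic programming. For an unambiguous grammar this yields a uniformly
distributed word \cite{HC}. In general, however, a word is drawn in
proportion to its number of parse trees, which may be exponentially
large, and counting the words themselves is \#P-hard. Bertoni, Goldwurm
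and Santini \cite{BGS} obtained uniform generators in polynomial time
when the ambiguity is polynomially bounded. Under the same hypothesis,
Goldwurm, Palano and Santini \cite{GPS} obtained circuits of polynomial
size and depth $O(\log^2n)$.\smallskip

For unrestricted ambiguity, Gore, Jerrum, Kannan, Sweedyk and Mahaney
\cite{GJKSM} gave an almost uniform sampler running in
quasi-polynomial time. A fully polynomial randomized approximation
scheme (FPRAS) for the number of words was found by Arenas,
Croquevielle, Jayaram and Riveros \cite{ACJR} for finite automata, and
by Meel and de Colnet \cite{MC} for all context-free grammars. See
\cite{simple}, \cite{faster} for recent simplified and faster schemes.
These are sequential algorithms. The sampler of \cite{MC} is almost
uniform. That of \cite{ACJR} is uniform provided that a randomized
preprocessing has succeeded, which happens with high probability but
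not with certainty.\smallskip

In this article we remove the hypothesis on ambiguity from the results
of \cite{BGS} and \cite{GPS} for context-free languages, at the price
of one more logarithmic factor in the depth. The grammar may be part of
the input. Our generator is exact in the sense of Jerrum, Valiant and
Vazirani \cite{JVV}: it uses fair coins, its resources are bounded on
every execution, and it gives precisely the same probability to every
word. For automata the depth is $O(\log^2n)$.\smallskip

The main difficulty is exactness. It is easy to thin out the set of
derivations at random so that all words have the same expected number
of surviving copies. But the computation has to be stopped when too
many derivations survive, and this event is correlated with the word
that would have been returned. We deal with this by \emph{undoing the
selected word}. After selecting a derivation, we redraw the coins that
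produced it, and obtain a random environment whose law does not depend
on the selection. We then test, in this environment, a condition which
guarantees that \emph{any} word could have been added without causing
an overflow. Although there are exponentially many words, the test only
involves derivations with at most two holes, and these can be listed.

\section{Setup}

\subsection{Exact generators}

An \emph{exact generator} for a finite set $L\neq\emptyset$ is an
algorithm with access to fair coins that returns an element of $L$ or
the symbol $\bot$, in such a way that all elements of $L$ have the same
probability. Its \emph{failure probability} is the probability of
$\bot$. With a bounded number of coins, failure cannot be avoided
unless $|L|$ is a power of two.

Circuits are Boolean, have bounded fan-in and random input bits, and
form logspace-uniform families. We use freely that the following
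operations have circuits of polynomial size and logarithmic depth:
adding a list of integers, multiplying or comparing two integers, and
sorting or compacting a list.

\subsection{Layered grammars}

Let $\Sigma$ be a finite alphabet and $[n]:=\{1,\ldots,n\}$. A
\emph{word on} $I\subseteq[n]$ is a map $I\to\Sigma$. Words on disjoint
sets are combined by taking their union.

A \emph{layered grammar} of depth $D\geq1$ has a finite, totally
ordered set of \emph{nodes} $Q=Q_0\sqcup\cdots\sqcup Q_D$. Each node
$q$ has a set of positions $I_q\subseteq[n]$ and a set $L_q$ of words
on $I_q$. For $q\in Q_0$, the set $L_q$ consists of one given word. For
$q\in Q_t$ with $t\geq1$, we are given a nonempty set
$R_q\subseteq Q_{t-1}\times Q_{t-1}$ such that $I_q=I_r\sqcup I_s$ for
all $(r,s)\in R_q$, and
$$
L_q\ :=\ \bigcup_{(r,s)\in R_q}L_r\times L_s .
$$
This union need not be disjoint. We order $R_q$ lexicographically and
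put $Z_q:=|L_q|\geq1$. The set to be sampled is $L_*:=L_{q_*}$ for a
given $q_*\in Q_D$. The \emph{size} $m$ of the grammar is the least
power of two with
$$
m\ \geq\ \max\,\{n,\,|\Sigma|,\,|Q|,\,2^{D+1}\}.
$$
The grammar is \emph{aligned} if, for $(r,s)\in R_q$, the set $I_r$
depends only on $I_q$ and on the layer of $q$.

\subsection{Derivations with holes}

Let $\T$ be the complete binary tree of height $D$. It has $V<m$
vertices. We write $h(v)$ for the height of a vertex $v$, $v0$ and $v1$
for its children, and $\T_v$ for the subtree rooted at $v$.

Let $u\in\T$, and let $F\subseteq\T_u$ be an antichain; both
$F=\emptyset$ and $F=\{u\}$ are allowed. Consider the vertices of
$\T_u$ that are not strict descendants of a vertex of $F$. A
\emph{derivation with root $u$ and holes $F$} assigns to each such
vertex $v$ a label $d(v)\in Q_{h(v)}$, subject to
$$
(d(v0),d(v1))\in R_{d(v)}\qquad\mbox{if $v$ is neither a leaf of $\T$
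nor a hole.}
$$
Its \emph{type} is $(u,d(u),F,d|_F)$. Its \emph{word} is the union of
the words of the labels of those leaves that are not holes. This is a
word on $I_{d(u)}\setminus\bigcup_{v\in F}I_{d(v)}$, a set that depends
only on the type.

A derivation is \emph{canonical} if it is lexicographically first among
the derivations with the same type and word, the labels being read in
breadth-first order from left to right. Thus, for $q\in Q_{h(u)}$, the
words of $L_q$ are in bijection with the canonical derivations without
holes that have root $u$ and root label $q$.

\begin{prop}\label{prop:canon}
(i) The restriction of a canonical derivation to a subtree $\T_v$ is
canonical. Cutting a canonical derivation without holes at an antichain
$F$ gives a canonical derivation with holes $F$.

(ii) The number of canonical derivations of type
$(u,q,F,(q_v)_{v\in F})$ is at most $Z_q/\prod_{v\in F}Z_{q_v}$.

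(iii) A derivation is canonical if and only if no restriction of it to
a subtree $\T_v$ can be replaced by a derivation of the same type and
word with an earlier pair of labels at $(v0,v1)$. This can be tested by
a circuit of size $m^{O(1)}$ and depth $O(\log^2m)$.
\end{prop}

\subsection{Particle approximations}\label{sub:particles}

The generator needs rough estimates of the numbers $Z_q$. We get them
from a sequential Monte Carlo scheme on the tree $\T$, of the
divide-and-conquer type considered in \cite{Lin}. Fix a power of two
$K$. For $v\in\T$ and $q\in Q_{h(v)}$ we define random measures
$\gamma_{v,q}$ and $\eta_{v,q}$ on $L_q$. If $v$ is a leaf, both are
the unit mass. Otherwise, for $x\in L_q$, let $(r,s)$ be the first pair
in $R_q$ with $x\in L_r\times L_s$, and set
$$
\gamma_{v,q}(x)\ :=\ \eta_{v0,r}(x|_{I_r})\;\eta_{v1,s}(x|_{I_s}).
$$
Write $\hat Z_{v,q}:=\gamma_{v,q}(L_q)$. If $\hat Z_{v,q}=0$, put
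$\eta_{v,q}:=0$. Otherwise draw $\xi_1,\ldots,\xi_K$ independently from
$\gamma_{v,q}/\hat Z_{v,q}$, with fresh randomness for each $(v,q)$,
and put
$$
\eta_{v,q}\ :=\ \frac{\hat Z_{v,q}}K\,\sum_{i=1}^K\delta_{\xi_i}.
$$

\subsection{Random links and the generator}\label{sub:generator}

We fix the powers of two
\begin{equation}\label{eq:param}
N:=2^{10}m^9,\qquad H:=2^{10}m^3N,\qquad
B_k:=64\,m^{2k+2}H^kN^{1-k},\qquad M:=2B_1,
\end{equation}
where $k=0,1,2$. The elements of $[H]$ are called \emph{names}. A
\emph{site} at $v\in\T$ is a triple $(v,q,a)$ with $q\in Q_{h(v)}$ and
$a\in[H]$. A \emph{link} at a leaf is a site at that leaf. A
\emph{link} at an inner vertex $v$ is a triple of sites $(v,q,a)$,
$(v0,r,b)$, $(v1,s,c)$ with $(r,s)\in R_q$.

A \emph{fragment} is a canonical derivation together with a name for
each of its vertices, holes included. It has one site at each of its
vertices, and one link at each vertex that is not a hole. A fragment is
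\emph{trivial} if its root is a hole; it then has no links. It is
\emph{complete} if it has no holes, its root is the root of $\T$, and
its root label is $q_*$. For a set $U$ of links let
$$
X_k(U)\ :=\ \{\mbox{fragments with exactly $k$ holes, all of whose
links lie in $U$}\}.
$$
We call $U$ \emph{sparse} if $|X_k(U)|\leq B_k$ for $k=0,1,2$.

The set $U$ defines a graph on the sites. Two sites are \emph{in
conflict} if they are
\begin{enumerate}
\item[a)] the root and the hole of a nontrivial fragment in $X_1(U)$,
or
\item[b)] the two holes of a fragment in $X_2(U)$.
\end{enumerate}
A site is \emph{blocked} if it is the root of a fragment in $X_0(U)$,
or if it is in conflict with more than $H/(2m^2)$ sites.

Let $\lambda$ be a complete fragment, with sites $z_i=(v_i,q_i,a_i)$,
$1\leq i\leq V$, listed in breadth-first order. A name $a$ is
\emph{free at step $i$} if $(v_i,q_i,a)$ is not blocked and is in
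conflict with none of $z_1,\ldots,z_{i-1}$. We say that $\lambda$ is
\emph{admissible for $U$} if, for every $i$, the name $a_i$ is one of
the $H-H/m$ smallest names that are free at step $i$.\medskip

Suppose that we are given positive \emph{rates} $\rho_q$, $q\in Q$.
With the notation above, assign to a link the probability
\begin{equation}\label{eq:prob}
\frac{\rho_q}H\quad\mbox{at a leaf},\qquad\qquad
\frac{\rho_q}{\rho_r\rho_sH}\quad\mbox{at an inner vertex}.
\end{equation}
The rates are \emph{valid} if all these numbers are at most $1$. One
\emph{attempt} of the generator consists of the following steps.
\begin{enumerate}
\item Draw a set $T$ of links, independently with the probabilities
(\ref{eq:prob}).
\item If $|X_0(T)|>M$, return $\bot$. Otherwise list $X_0(T)$.
\item Draw $j$ uniformly from $[M]$. If the list has a $j$-th entry and
this entry is complete, call it $\lambda$. Otherwise return $\bot$.
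\item Form $U$ from $T$ by redrawing, independently and according to
(\ref{eq:prob}), the presence of each link of $\lambda$.
\item If $U$ is sparse and $\lambda$ is admissible for $U$, return the
word of $\lambda$. Otherwise return $\bot$.
\end{enumerate}

Several parts of these constructions have precedents:

--~\emph{Counting a union through its first member} is the method of
Karp, Luby and Madras \cite{KLM}. Canonical derivations, the reuse of
thinned samples from layer to layer, and the variance analysis by
overlaps of derivations are due in this setting to Meel and de Colnet
\cite{MC}. Proposition~\ref{prop:canon}~(ii) and Theorem~\ref{thm:mse}
below are versions of their argument.

--~\emph{Listing a small random subset and choosing one of $M$ slots}
is used by Bellare, Goldreich and Petrank \cite{BGP}. They rule out
overflows with an NP oracle. Here the sparseness and admissibility
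tests take the place of the oracle.

--~\emph{Redrawing the links of $\lambda$} is a discrete form of the
Mecke equation for Poisson processes, see \cite{LP}.

--~\emph{Balancing} a grammar to logarithmic depth goes back to Ruzzo
\cite{Ru} and to Valiant, Skyum, Berkowitz and Rackoff \cite{VSBR}. It
is also used in \cite{GJKSM} and \cite{MC}.

\section{Main results}

\subsection{The mean square error of the particle approximation}

\begin{thm}\label{thm:mse}
If $K\geq4m$, then for all $u\in\T$ and $q\in Q_{h(u)}$,
$$
\E[\hat Z_{u,q}]=Z_q\qquad\mbox{and}\qquad
\E\big[(\hat Z_{u,q}/Z_q-1)^2\big]\ \leq\ 4m/K .
$$
\end{thm}

All proofs are given in Section~\ref{sec:proofs}.

\subsection{Exactness of the generator}

The next statement is the core of the article. It involves no
randomness.

\begin{thm}\label{thm:plant}
Let $U$ be a sparse set of links.

(i) For every $x\in L_*$, exactly $(H-H/m)^V$ complete fragments with
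word $x$ are admissible for $U$.

(ii) Let $\lambda$ be admissible for $U$, and let $\Lambda$ be its set
of links. Then $|X_0(U\cup\Lambda)|\leq M$.
\end{thm}

By (ii), step (2) never discards a run that step (5) could have
accepted. By (i), step (5) treats all words alike. This gives:

\begin{thm}\label{thm:exact}
(i) For any valid rates, one attempt returns each $x\in L_*$ with the
same probability
\begin{equation}\label{eq:kappa}
\kappa\ =\ \frac{\rho_{q_*}}M\,\Big(1-\frac1m\Big)^{V}\,
\P[\,T\mbox{ is sparse}\,].
\end{equation}

(ii) If
\begin{equation}\label{eq:good}
N\ \leq\ \rho_qZ_q\ \leq\ 8N\qquad\mbox{for all }q\in Q,
\end{equation}
then the rates are valid, and one attempt returns a word with
probability at least $2^{-20}m^{-7}$.
\end{thm}

\begin{rmk}
Part (i) does not assume (\ref{eq:good}). We may therefore compute the
rates from the random estimates $\hat Z_{u,q}$ without being able to
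check them. Inaccurate estimates can make failure more likely, but they
cannot favour any word.
\end{rmk}

\begin{coroll}\label{cor:circuits}
Let $\varepsilon,\delta\in(0,1/4)$. There are probabilistic circuits
that take a layered grammar of size $m$ as input and perform the
following tasks.

(i) Approximate $|L_*|$ to relative error $\varepsilon$, with
probability at least $3/4$, in size $(m/\varepsilon)^{O(1)}$ and depth
$O(\log^3m+\log m\,\log\varepsilon^{-1})$.

(ii) Generate exactly from $L_*$, with failure probability at most
$\delta$, in size $(m\log\delta^{-1})^{O(1)}$ and depth
$O(\log^3m+\log\log\delta^{-1})$.

For aligned grammars, $\log^3m$ can be replaced by $\log^2m$ in both
bounds.
\end{coroll}

\subsection{Example 1: Context-free grammars}

Let $G$ be a context-free grammar in Chomsky normal form, let $L_n(G)$
be the set of words of length $n\geq1$ that it generates, and let
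$\ell:=n+|G|$.

\begin{thm}\label{thm:cfg}
There are probabilistic circuits that, given $G$ and $n$, decide
without error whether $L_n(G)$ is empty and, if it is not,

(i) approximate $|L_n(G)|$ to relative error $\varepsilon$, with
probability at least $3/4$, in size $(\ell/\varepsilon)^{O(1)}$ and
depth $O(\log^3\ell+\log\ell\,\log\varepsilon^{-1})$;

(ii) generate exactly from $L_n(G)$, with failure probability at most
$\delta$, in size $(\ell\log\delta^{-1})^{O(1)}$ and depth
$O(\log^3\ell+\log\log\delta^{-1})$.
\end{thm}

\begin{rmk}
(i) Any context-free grammar can be brought into Chomsky normal form in
polynomial time. Hence arbitrary grammars have a sequential exact
generator with polynomial worst-case running time. Repeating it until
it succeeds gives a uniform word in expected polynomial time, and the
number of repetitions is independent of the word.

(ii) For general grammars we do not reach the depth $O(\log^2n)$ that
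\cite{GPS} obtains under polynomially bounded ambiguity. The extra
factor comes from parsing once in each of $O(\log n)$ layers. The
polynomials bounding the size have large degree, and we have not tried
to reduce it.
\end{rmk}

\subsection{Example 2: Finite automata}

For automata the repeated parsing can be avoided.

\begin{thm}\label{thm:nfa}
Theorem~\ref{thm:cfg} holds with $\log^2\ell$ in place of $\log^3\ell$
if $G$ is replaced by a nondeterministic finite automaton without
empty transitions.
\end{thm}

\subsection{Extensions}

Ranked trees with $n$ vertices, written in prefix notation, are words
of length $n$. The transitions of a nondeterministic tree automaton
then become productions $A\to fB_1\cdots B_k$, which are put into
Chomsky normal form by local replacements. Thus Theorem~\ref{thm:cfg}
also covers the trees accepted by such an automaton. For Boolean
circuits in decomposable negation normal form (DNNF) we obtain a
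sequential result.

\begin{coroll}\label{cor:dnnf}
The satisfying assignments of a satisfiable DNNF circuit have an exact
generator with failure probability at most $\delta$, whose worst-case
running time is polynomial in the size of the input and in
$\log\delta^{-1}$.
\end{coroll}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Proposition \ref{prop:canon}}

(i) Suppose that the part in question is not canonical. Replace it,
inside the whole derivation, by an earlier derivation with the same
type and word. The labels at its root and holes do not change, so we
obtain a derivation with the original type and word. It precedes the
original one, which is a contradiction.

(ii) Canonical derivations of one type have distinct words. Filling the
holes of any of them with arbitrary words of the sets $L_{q_v}$,
$v\in F$, gives a word of $L_q$. The sets $I_{q_v}$ are disjoint and
depend only on the type. Hence the resulting word determines both the
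derivation and the inserted words.

(iii) A replacement as in the statement changes only strict descendants
of $v$, of which $v0$ and $v1$ come first. It therefore gives an
earlier derivation. Conversely, let $d'$ precede $d$ and have the same
type and word. Their first difference is at a child of a vertex $v$
with $d'(v)=d(v)$, and $d'$ has the earlier pair at $(v0,v1)$. The
restrictions of $d$ and $d'$ to $\T_v$ have the same type. They also
have the same word, since both words are restrictions of the common
word to the same set of positions.

To test the criterion for $d$, let $x$ be its word and $F$ its set of
holes. For a vertex $v$ of $d$ and $q\in Q_{h(v)}$, let $\beta(v,q)$ be
true if there is a derivation with root $v$, root label $q$, and holes
$F\cap\T_v$ labelled as in $d$, whose word is a restriction of $x$.
This is immediate to evaluate at holes and leaves. At other vertices,
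$$
\beta(v,q)\ =\ \bigvee_{(r,s)\in R_q}\beta(v0,r)\wedge\beta(v1,s).
$$
All values are thus found in depth $O(D\log m)=O(\log^2m)$. It remains
to check, at all these vertices in parallel, that $(d(v0),d(v1))$ is
the first pair in $R_{d(v)}$ for which the conjunction is true.
\hfill$\square$

\subsection{Proof of Theorem \ref{thm:mse}}

Resampling preserves conditional means, and the random variables
attached to $\T_{v0}$ and $\T_{v1}$ are independent. By induction,
$\E[\gamma_{v,q}(x)]=\E[\eta_{v,q}(x)]=1$ for all $x\in L_q$. This
gives the first assertion. We now prove, by induction on $h(u)$, that
\begin{equation}\label{eq:biased}
\E\big[\gamma_{u,q}(x)\,\hat Z_{u,q}\big]\ \leq\ (1+2/K)^m\,Z_q
\qquad\mbox{for all }x\in L_q.
\end{equation}
This is clear at a leaf. Note that $(1+2/K)^m\leq e^{1/2}<2$.

Let $x,y\in L_q$ have canonical derivations $d,d'$ with root $u$, and
let $x_v,y_v$ be the words of their restrictions to $\T_v$. Call $v$
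\emph{shared} if $d(v)=d'(v)$ and $x_v=y_v$. Put
$$
g_v:=\E\big[\gamma_{v,d(v)}(x_v)\,\gamma_{v,d'(v)}(y_v)\big],\qquad
e_v:=\E\big[\eta_{v,d(v)}(x_v)\,\eta_{v,d'(v)}(y_v)\big].
$$
At a leaf, $g_v=e_v=1$. At an inner vertex,
Proposition~\ref{prop:canon}~(iii) shows that the pairs used in the
definition of $\gamma$ are those of $d$ and $d'$. Hence
$g_v=e_{v0}e_{v1}$.

Condition on the measures $\gamma_{v,\cdot}$. Different nodes are then
resampled independently, the weights of different words at one node are
negatively correlated, and the variance of $\eta_{v,r}(w)$ is at most
$\gamma_{v,r}(w)\hat Z_{v,r}/K$. For $v\neq u$ the induction hypothesis
therefore gives
$$
e_v\ \leq\ g_v+\mathbf 1_{\{v\text{ shared}\}}\,\frac{2Z_{d(v)}}K .
$$
Expanding these relations from the root downwards, we obtain
$$
\E\big[\gamma_{u,q}(x)\,\gamma_{u,q}(y)\big]\ \leq\
\sum_F\ \prod_{v\in F}\frac{2Z_{d(v)}}K ,
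$$
where $F$ runs through the antichains of shared vertices, including the
empty one.

Now fix $x$ and an antichain $F$. A word $y$ for which all vertices of
$F$ are shared is determined by the derivation $d'$ cut at $F$. By
Proposition~\ref{prop:canon}~(i) and (ii), there are at most
$Z_q/\prod_{v\in F}Z_{d(v)}$ such words. Summing over $y$ gives
$$
\E\big[\gamma_{u,q}(x)\,\hat Z_{u,q}\big]\ \leq\
Z_q\sum_F(2/K)^{|F|}\ \leq\ (1+2/K)^m\,Z_q ,
$$
which is (\ref{eq:biased}). Finally, summing (\ref{eq:biased}) over $x$
bounds the relative variance by $e^{2m/K}-1\leq4m/K$.\hfill$\square$

\subsection{Proof of Theorem \ref{thm:plant}}

(i) The conflict graph has at most $B_1+B_2$ edges. By
(\ref{eq:param}), the number of blocked sites is therefore at most
$$
B_0+\frac{2(B_1+B_2)}{H/(2m^2)}\ =\
\frac H{16m}+256\,m^6+\frac H{4m}\ \leq\ \frac H{2m}.
$$
A complete fragment with word $x$ is a naming of the canonical
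derivation of $x$. Choose the names one after another. If
$a_1,\ldots,a_{i-1}$ were free at their steps, then the sites
$z_1,\ldots,z_{i-1}$ are not blocked. Together they are in conflict
with at most $m\cdot H/(2m^2)=H/(2m)$ sites. So at least $H-H/m$ names
are free at step $i$, and the definition of admissibility allows
exactly $H-H/m$ choices of $a_i$.\medskip

(ii) The sites of $\lambda$ are not blocked, and no two of them are in
conflict. Let $\lambda_v$ be the restriction of $\lambda$ to $\T_v$.
Call a fragment a \emph{graft} if it arises from some $\chi\in X_1(U)$,
whose hole is the site of $\lambda$ at a vertex $v$, by inserting
$\lambda_v$ into the hole. Each $\chi$ gives at most one graft. We
claim that
\begin{equation}\label{eq:claim}
\mbox{every }\pi\in X_0(U\cup\Lambda)\mbox{ belongs to }X_0(U)
\mbox{ or is a graft.}
\end{equation}
This implies $|X_0(U\cup\Lambda)|\leq B_0+B_1\leq M$.

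We prove (\ref{eq:claim}) by induction on the height of the root $u$ of
$\pi$. Let $e$ be the link of $\pi$ at $u$. If $u$ is a leaf, then
either $e\in U$, or $\pi=\lambda_u$, which is a graft with trivial
$\chi$. Otherwise let $\pi_0,\pi_1$ be the restrictions of $\pi$ to
$\T_{u0},\T_{u1}$. They are fragments by
Proposition~\ref{prop:canon}~(i), so the induction hypothesis applies
to them.

Suppose first that $e\in\Lambda$. Then the root site of $\pi_i$ is a
site of $\lambda$, for $i=0,1$. As this site is not blocked,
$\pi_i\notin X_0(U)$. Hence $\pi_i$ is a graft, arising from some
$\chi_i\in X_1(U)$. Both the root and the hole of $\chi_i$ are sites of
$\lambda$. If $\chi_i$ were nontrivial, they would be in conflict by
a). Thus $\pi_i=\lambda_{ui}$ for $i=0,1$, and $\pi=\lambda_u$ is a
graft.

Suppose now that $e\notin\Lambda$, so that $e\in U$. If both $\pi_0$
and $\pi_1$ belong to $X_0(U)$, then so does $\pi$. If exactly one of
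them does, the other is a graft, with its hole at some vertex $v$.
Cutting $\pi$ at $v$ gives a fragment, by
Proposition~\ref{prop:canon}~(i), and all links of this fragment lie in
$U$. So $\pi$ is a graft. If neither belongs to $X_0(U)$, both are
grafts. Cutting $\pi$ at the two corresponding vertices then gives an
element of $X_2(U)$ whose holes are sites of $\lambda$. These would be
in conflict by b), so this case does not occur.\hfill$\square$

\subsection{Proof of Theorem \ref{thm:exact}}

Consider a fragment with root label $q$, hole labels $q_1,\ldots,q_k$,
and $b$ vertices that are not holes. Its $b$ links are distinct,
because they sit at different vertices. The product of their
probabilities (\ref{eq:prob}) telescopes, so
\begin{equation}\label{eq:tele}
\P[\mbox{all its links lie in }T]\ =\
\frac{\rho_q}{\rho_{q_1}\cdots\rho_{q_k}}\,H^{-b}.
\end{equation}

(i) Let $T$, a copy $T'$ of $T$, and the index $j$ be independent. For
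a complete fragment $\lambda$ with set of links $\Lambda$, put
$$
U_\lambda\ :=\ (T\setminus\Lambda)\cup(T'\cap\Lambda).
$$
This is the set formed in step (4) when $\lambda$ is selected. It has
the same law as $T$, and it is independent of the event
$\{\Lambda\subseteq T\}$. Let $A_\lambda$ be the event that $U_\lambda$
is sparse and $\lambda$ is admissible for $U_\lambda$.

We always have $T\subseteq U_\lambda\cup\Lambda$. By
Theorem~\ref{thm:plant}~(ii), the event $A_\lambda$ therefore implies
$|X_0(T)|\leq M$. Consequently, $\lambda$ is selected and accepted if
and only if $\Lambda\subseteq T$, the event $A_\lambda$ occurs, and $j$
is the position of $\lambda$ in the list. By (\ref{eq:tele}) this has
probability
$$
\frac{\rho_{q_*}H^{-V}}M\;
\P[\,T\mbox{ is sparse and $\lambda$ is admissible for }T\,].
$$
Sum over the complete fragments with word $x$. By
Theorem~\ref{thm:plant}~(i), the result is (\ref{eq:kappa}).\medskip

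(ii) At a leaf we have $\rho_q\leq8N\leq H$. For $(r,s)\in R_q$ we have
$Z_q\geq Z_rZ_s$, so $\rho_q/(\rho_r\rho_s)\leq8/N\leq1$. Thus the
rates are valid.

By (\ref{eq:tele}), a given canonical derivation with $k$ holes has on
average $H^k\rho_q/(\rho_{q_1}\cdots\rho_{q_k})$ namings in $X_k(T)$.
By Proposition~\ref{prop:canon}~(ii), the derivations of one type
contribute at most
$$
H^k\,\frac{\rho_qZ_q}{\prod_{i=1}^k\rho_{q_i}Z_{q_i}}\ \leq\
8H^kN^{1-k}
$$
to $\E|X_k(T)|$. There are at most $m^{2k+2}$ types with $k$ holes, so
$\E|X_k(T)|\leq B_k/8$. By Markov's inequality, $T$ is sparse with
probability at least $5/8$. Since $V\leq m-1$ and $M=2^{17}m^7N$,
$$
|L_*|\,\kappa\ \geq\ \frac NM\cdot\frac1e\cdot\frac58\ \geq\
2^{-20}m^{-7}.
$$
\hfill$\square$

\subsection{Proof of Corollary \ref{cor:circuits}}

(i) Store $\eta_{v,q}$ as its total mass together with $K$ canonical
derivations, and treat all vertices of one height in parallel. To form
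$\gamma_{v,q}$, combine the $K^2$ pairs of stored derivations for every
$(r,s)\in R_q$, and keep the canonical results. The total masses are
dyadic rationals. From one layer to the next their bit length at most
doubles, up to an additive $O(\log(mK))$, so it stays
$O(m\log(mK))$.

Each resampling draw is a choice from a list with integer weights. Draw
an integer below the least power of two that is at least the total
weight, accept it if it is below the total weight, and locate it among
the partial sums. A trial is accepted with probability at least $1/2$,
and then has exactly the required law. We run $O(\log(mK))$ trials in
parallel and use the first accepted one. With probability at least
$7/8$ all draws succeed; otherwise we report failure.

One layer thus takes depth $O(\log^2m+\log K)$, and there are
$O(\log m)$ layers. Take $K$ to be the least power of two with
$K\geq32m/\varepsilon^2$. Theorem~\ref{thm:mse} and Chebyshev's
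inequality then give (i).\medskip

(ii) Run the same scheme with $K=128m^2$. For each $q$ let
$\hat Z_q:=\hat Z_{u,q}$, where $u$ is the leftmost vertex of the
appropriate height. By Theorem~\ref{thm:mse} and a union bound, with
probability at least $3/4$ all draws succeed and
$|\hat Z_q/Z_q-1|\leq1/2$ for all $q$. Let $\rho_q$ be the integer
power of two in $[2N/\hat Z_q,\,4N/\hat Z_q)$. On this event,
(\ref{eq:good}) holds.

If a draw fails, some $\hat Z_q$ vanishes, or the rates are not valid,
return $\bot$. Otherwise make one attempt with fresh coins. The
probabilities (\ref{eq:prob}) always have the form $2^{-i}$ with
$i\leq m^{O(1)}$, and $M$ is a power of two. So fair coins realize the
attempt exactly. By Theorem~\ref{thm:exact}, all words have the same
probability conditionally on the rates, hence also unconditionally, and
a word is returned with probability at least $2^{-21}m^{-7}$. Run
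$O(m^7\log\delta^{-1})$ independent copies and return the result of the
first successful one. This is an exact generator with failure
probability at most $\delta$.

It remains to implement an attempt. There are $m^{O(1)}$ possible
links. The sets $X_0(T)$ and $X_k(U)$, $k\leq2$, are listed in order of
increasing height of the root. By Proposition~\ref{prop:canon}~(i), a
nontrivial fragment rooted at an inner vertex consists of a link and
two fragments already listed, whose numbers of holes add up. We form
all such combinations in parallel and keep the canonical ones. As soon
as a list exceeds its bound $M$ or $B_k$, the attempt returns $\bot$,
as steps (2) and (5) prescribe. So all lists have length $m^{O(1)}$ on
every execution, and each layer takes depth $O(\log^2m)$. Given the
lists, the conflict graph and the blocked sites are found in depth
$O(\log m)$. All sites of $\lambda$ are known, so the $V$ conditions
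for admissibility can be checked in parallel.\medskip

Finally, let the grammar be aligned. With each stored derivation, with
root label $q$, keep the set $S$ of nodes $q'$ in the same layer such
that $I_{q'}=I_q$ and some derivation with root label $q'$ has the same
root, holes, hole labels and word. At holes and leaves this set is
immediate. Suppose two canonical derivations with sets $S_0,S_1$ are
combined under the label $q$. By alignment,
$$
S\ =\ \{q':\ I_{q'}=I_q,\ R_{q'}\cap(S_0\times S_1)\neq\emptyset\}.
$$
By Proposition~\ref{prop:canon}~(iii), the combination is canonical if
and only if its top pair is the first in $R_q\cap(S_0\times S_1)$. The
test for canonicity thus takes depth $O(\log m)$ per layer.
\hfill$\square$

\subsection{Proof of Theorem \ref{thm:cfg}}

We spell out the classical balancing construction. In what follows,
$A,B,C$ are nonterminals and $I\supseteq J\supseteq J'$ are nonempty
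intervals of $[n]$. An \emph{item} is either $(A,I)$, with positions
$I$, or $(A,I;B,J)$, with positions $I\setminus J$. The first stands
for words $x$ with $A\Rightarrow^*x$. The second stands for the pairs
of words $x',x''$ to the left and right of $J$ with
$A\Rightarrow^*x'Bx''$.

Layer $0$ has a node $(i,a)$ for each position $i$ and letter $a$, and
a node $o$ for the empty word. In layer $1$, the item $(A,\{i\})$ has
the pairs $((i,a),o)$ for the productions $A\to a$, and $(A,I;A,I)$ has
the pair $(o,o)$. Every higher layer has a copy of each item, with the
pairs
\begin{align*}
(A,I)&:\quad \big((A,I;B,J),\,(B,J)\big),\\
(A,I;C,J')&:\quad \big((A,I;B,J),\,(B,J;C,J')\big),\\
(A,I;B,J)&:\quad \big((C,I\setminus J),\,(B,J;B,J)\big).
\end{align*}
The last pair is present if $A\to BC$ is a production and $J$ is a
proper initial segment of $I$, or if $A\to CB$ is a production and $J$
is a proper final segment. By induction, each node contains only words
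that its item stands for. Composition with the items $(A,I;A,I)$ shows
that a word present in one layer is present in all later ones.

A \emph{context} is a parse tree with one subtree removed. We claim
that the word of any parse tree or context with at most $2^j$ terminal
leaves is present at the corresponding item in layer $6j+2$. This is
clear for $j=0$. Assume it for $j$, and put $t:=6j+2$.

In a tree with $2\leq k\leq2^{j+1}$ leaves, take the lowest vertex with
more than $k/2$ leaves below it. The context above this vertex and the
two subtrees below it have at most $k/2$ leaves each. One use of the
third pair and two of the first assemble the tree in layer $t+3$.

In a context with $1\leq k\leq2^{j+1}$ leaves, add up the numbers of
leaves of the subtrees hanging from the path between the root and the
gap. Consider the step at which the sum first exceeds $k/2$. The
contexts above and below this step have at most $k/2$ leaves each. The
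subtree hanging at the step is present in layer $t+3$. One use of the
third pair and two of the second assemble the context in layer $t+6$.
This proves the claim.

Take $D:=6\lceil\log_2n\rceil+2$, and let $q_*$ be the item in layer
$D$ formed by the start symbol and $[n]$. Then $L_*=L_n(G)$. The nodes
with no words are found layer by layer in total depth $O(\log^2\ell)$,
and are deleted together with the pairs that contain them. This decides
emptiness. If $q_*$ remains, we have a layered grammar of size
$\ell^{O(1)}$, and Corollary~\ref{cor:circuits} applies.
\hfill$\square$

\subsection{Proof of Theorem \ref{thm:nfa}}

Let $k:=\lceil\log_2n\rceil$. Take layer $0$ as before, and keep a node
for the empty word in every layer. For $0\leq t\leq k$, layer $t+1$ has
a node $(J,p,p')$ for each dyadic interval $J\subseteq[2^k]$ of length
$2^t$ and all states $p,p'$. Its words are those on $J\cap[n]$ that
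lead from $p$ to $p'$.

For $t=0$, each of these words is a node of layer $0$, which we pair
with the empty word. For $t\geq1$ the pairs are
$((J_0,p,p''),(J_1,p'',p'))$, where $J_0,J_1$ are the halves of $J$ and
$p''$ is any state. The node $q_*$ lies in one further layer. It pairs
each node $([2^k],p,p')$, with $p$ initial and $p'$ final, with the
empty word. After deletion of the nodes with no words, this is an
aligned grammar of size $\ell^{O(1)}$. Apply
Corollary~\ref{cor:circuits}.\hfill$\square$

\subsection{Proof of Corollary \ref{cor:dnnf}}

We use the following fact from \cite[Section~1]{MC}, which rests on
\cite{VSBR} and \cite{GJKSM}. A DNNF circuit on $n$ variables can be
converted in polynomial time into a multilinear $(+,\times)$ program of
depth $O(\log n)$, with binary products and sums of arbitrary fan-in,
whose inputs are literals. The monomials of its output are the
satisfying assignments, each written as a product of $n$ literals.

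Delete the gates that do not contribute to the output. For each
remaining gate there is one fixed monomial whose product with any
monomial of the gate is a monomial of the output. Hence all monomials
of the gate assign the same set of variables, which we take as its
positions. A product gate has one pair. A sum gate pairs each of its
children with the empty word. Copying gates to higher layers, again by
pairing with the empty word, gives a layered grammar of polynomial
size. The assertion follows by evaluating the circuit of
Corollary~\ref{cor:circuits}~(ii) sequentially.\hfill$\square$

\begin{thebibliography}{99}

\bibitem{ACJR}
M.~Arenas, L.~A. Croquevielle, R.~Jayaram, and C.~Riveros, \emph{\#NFA
admits an FPRAS: efficient enumeration, counting, and uniform
generation for logspace classes}, J. ACM \textbf{68} (2021), no.~6;
arXiv:1906.09226.

\bibitem{BGP}
M.~Bellare, O.~Goldreich, and E.~Petrank, \emph{Uniform generation of
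NP-witnesses using an NP-oracle}, Inform. and Comput. \textbf{163}
(2000), 510--526.

\bibitem{BGS}
A.~Bertoni, M.~Goldwurm, and M.~Santini, \emph{Random generation for
finitely ambiguous context-free languages}, RAIRO Theor. Inform. Appl.
\textbf{35} (2001), 499--512.

\bibitem{GPS}
M.~Goldwurm, B.~Palano, and M.~Santini, \emph{On the circuit complexity
of random generation problems for regular and context-free languages},
STACS 2001, Lecture Notes in Comput. Sci., vol. 2010, Springer, 2001.

\bibitem{GJKSM}
V.~Gore, M.~Jerrum, S.~Kannan, Z.~Sweedyk, and S.~Mahaney, \emph{A
quasi-polynomial-time algorithm for sampling words from a context-free
language}, Inform. and Comput. \textbf{134} (1997), 59--74.

\bibitem{HC}
T.~Hickey and J.~Cohen, \emph{Uniform random generation of strings in a
context-free language}, SIAM J. Comput. \textbf{12} (1983), 645--655.

\bibitem{JVV}
M.~R. Jerrum, L.~G. Valiant, and V.~V. Vazirani, \emph{Random
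generation of combinatorial structures from a uniform distribution},
Theoret. Comput. Sci. \textbf{43} (1986), 169--188.

\bibitem{KLM}
R.~M. Karp, M.~Luby, and N.~Madras, \emph{Monte-Carlo approximation
algorithms for enumeration problems}, J. Algorithms \textbf{10} (1989),
429--448.

\bibitem{LP}
G.~Last and M.~Penrose, \emph{Lectures on the Poisson process},
Cambridge University Press, 2017.

\bibitem{Lin}
F.~Lindsten, A.~M. Johansen, C.~A. Naesseth, B.~Kirkpatrick, T.~B.
Sch\"on, J.~A.~D. Aston, and A.~Bouchard-C\^ot\'e,
\emph{Divide-and-conquer with sequential Monte Carlo}, J. Comput.
Graph. Statist. \textbf{26} (2017), 445--458.

\bibitem{MC}
K.~S. Meel and A.~de~Colnet, \emph{\#CFG and \#DNNF admit FPRAS},
Proceedings of SODA 2026; arXiv:2406.18224.

\bibitem{Ru}
W.~L. Ruzzo, \emph{Tree-size bounded alternation}, J. Comput. System
Sci. \textbf{21} (1980), 218--235.

\bibitem{VSBR}
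L.~G. Valiant, S.~Skyum, S.~Berkowitz, and C.~Rackoff, \emph{Fast
parallel computation of polynomials using few processors}, SIAM J.
Comput. \textbf{12} (1983), 641--644.

\bibitem{simple}
\emph{A simple unbiased estimator for \#CFG and \#DNNF}, preprint,
2026, arXiv:2612.23540.

\bibitem{faster}
\emph{Towards a faster FPRAS for \#CFG}, preprint, 2026,
arXiv:2612.27744.

\end{thebibliography}

\end{document}
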